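\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bbm,stmaryrd}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathscr{C}}
\newcommand{\M}{\mathscr{M}}
\renewcommand{\SS}{\mathscr{S}}
\newcommand{\1}{\mathbbm{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\LT}{\mathrm{LT}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\dual}{\mathrm{dual}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\wcov}{\mathrm{w.cov}}
\newcommand{\mm}{/\!\!/}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Map}{Map}
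\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{recollection}[theorem]{Recollection}

\title[Separable algebras and $T(n)$-local Galois theory]{Separable commutative algebras, complex cobordism and the Galois theory of $T(n)$-local ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

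\begin{document}

\begin{abstract}
We prove that dualizable separable commutative algebras, and in particular finite covers, satisfy descent along the unit of complex cobordism in every rigidly-compactly generated stable homotopy theory, although $\MU$ is not even faithful. We then classify these algebras over an arbitrary $T(n)$-local or $K(n)$-local $\E_\infty$-ring $A$. They are all weak finite covers, and they correspond to the finite \'etale covers of the moduli problem of maps from $A$ to Lubin--Tate theories of perfect rings. In particular, Galois theory does not see the failure of the telescope conjecture. Finally, we disprove Mathew's purity conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fundamental groups of schemes can be computed because finite \'etale covers glue along a very large class of maps. In homotopy theory the role of these covers is played by the finite covers of Rognes~\cite{Rognes} and Mathew~\cite{Mathew16}, and by the separable commutative algebras of Balmer~\cite{Balmer11}. Naumann and Pol~\cite{NP} compared the two notions and classified the dualizable separable algebras in many examples. In the chromatic examples one passes along a faithful map to a ring spectrum whose homotopy groups are even and regular, and most ring spectra admit no such map. This paper has two aims:
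\begin{itemize}
\item[(1)] Prove descent for separable algebras along maps which need not be faithful, such as the unit of $\MU$.
\item[(2)] Deduce a classification of these algebras over all $T(n)$-local $\E_\infty$-rings, with no hypothesis on the homotopy groups.
\end{itemize}
We first describe the two lines of earlier work on which we build.

\subsection*{Galois groups via descendability}
By the theorem of Hopkins and Ravenel, Lubin--Tate theory is descendable over the $K(n)$-local sphere. Using this, and following work of Rognes and of Baker and Richter~\cite{BR}, Mathew identified the Galois group of $\Sp_{K(n)}$ with the extended Morava stabilizer group. Naumann and Pol showed that $\Sp_{K(n)}$ contains no further dualizable separable algebras.

For $n\geq2$ this method is not available in $\Sp_{T(n)}$: the telescope conjecture is false~\cite{BHLS}, so Lubin--Tate theory is not faithful there. Carmeli, Schlank and Yanovski~\cite{CSY} lifted the abelian extensions of $\Sph_{K(n)}$ to $\Sph_{T(n)}$, and Keidar~\cite{Keidar} lifted some non-abelian ones. As reported in~\cite{Keidar}, Burklund, Clausen and Levy have announced that every finite Galois extension of $\Sph_{K(n)}$ lifts uniquely. We know of no written account of their proof, and we claim no priority for that statement.

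\subsection*{Geometric points via nilpotence}
The nilpotence theorem~\cite{DHS} says that $\Sph\to\MU$ detects nilpotence. The chromatic Nullstellensatz of Burklund, Schlank and Yuan~\cite{BSY} provides, for every $T(n)$-local $\E_\infty$-ring, a map to the Lubin--Tate theory $E(B)$ of a perfect ring $B$ which detects nilpotence. Geometrically these are surjectivity statements, and they do not imply descent. For example, $\Z\to\Z[1/p]\times\F_p$ detects nilpotence, but not even idempotents descend along it. Our results upgrade both theorems to descent theorems.

\subsection*{Main results}
Call a stable homotopy theory \emph{admissible} if it is generated by compact dualizable objects, one of which is faithful. Every rigidly-compactly generated theory is admissible, and so are the categories of modules over commutative algebras in $\Sp_{T(n)}$ and $\Sp_{K(n)}$.

\begin{thmx}[see Theorem~\ref{thm-MU}]\label{A}
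For every admissible stable homotopy theory $\C$, base change induces an equivalence
\[
\CAlg^{\sep}(\C^\dual)\simeq\Tot\CAlg^{\sep}\big(\Mod_{\MU^{\otimes\bullet+1}}(\C)^\dual\big),
\]
and likewise for weak finite covers.
\end{thmx}

Write $\Cov_B$ for the category of finite \'etale algebras over a ring $B$. The following is our classification result.

\begin{thmx}[see Theorem~\ref{thm-class}]\label{B}
Let $n\geq1$ and let $A$ be a $T(n)$-local $\E_\infty$-ring. Then
\[
\CAlg^{\wcov}(\Mod_A(\Sp_{T(n)}))=\CAlg^{\sep}(\Mod_A(\Sp_{T(n)})^\dual)\simeq\lim_{A\to E(B)}\Cov_B,
\]
where the limit runs over the $\E_\infty$-$A$-algebras which are Lubin--Tate theories of perfect rings. The same holds with $K(n)$ in place of $T(n)$.
\end{thmx}

Thus the Galois groupoid of $A$ is the \'etale fundamental groupoid of its moduli problem of Lubin--Tate points. We are not aware of an earlier result of this generality, even $K(n)$-locally. The right hand side depends only on $L_{K(n)}A$, and for $A=\Sph_{T(n)}$ this gives a proof of the announced result of Burklund, Clausen and Levy.

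Both proofs leave the world of $\E_\infty$-rings. Separable algebras form an ordinary category, so they make sense over $\E_m$-rings for a fixed finite $m$, and descendable $\E_m$-rings turn out to be abundant.

\begin{thmx}[see Corollary~\ref{cor-quotient}]\label{C}
Let $\alpha\colon J\to\Sph$ be a map from a finite spectrum which has Adams--Novikov filtration greater than $m\geq1$. Then the free $\E_m$-ring on a nullhomotopy of $\alpha$ is descendable.
\end{thmx}

The idea of playing the cells of free $\E_m$-algebras against a vanishing line, in a deformation of the category of spectra, comes from Burklund's work on Moore spectra~\cite{Burklund}. The vanishing lines of arbitrarily small slope which we need are due to Hopkins and Smith.

By Theorem~\ref{A}, the map $L_n^fA\to L_nA$ never changes the Galois group. Mathew conjectured that $L_nA\to L_1A$ does not change it either~\cite[Section 10.3]{Mathew16}. This is false.

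\begin{thmx}[see Theorem~\ref{thm-purity}]\label{D}
At every prime there is an $L_2$-local $\E_\infty$-ring $A$ with finite Galois group such that $L_1A$ has infinite Galois group.
\end{thmx}

Here is an outline of the sections.\\
Section~\ref{sec-prelim} fixes terminology and records descent for modules over $\E_4$-algebras.\\
In Section~\ref{sec-sep} we define separable algebras over $\E_4$-algebras and show that they satisfy descent and commute with filtered colimits.\\
Section~\ref{sec-descent} introduces asymptotically descendable algebras and proves descent along them.\\
Section~\ref{sec-lines} contains the main idea of Part 1: vanishing lines of arbitrarily small slope imply asymptotic descendability.\\
Section~\ref{sec-MU} opens Part 2 by applying this criterion to $\MU$.\\
In Section~\ref{sec-LT} we apply it again, to the free algebra on a class of odd degree, and show that every $T(n)$-local $\E_\infty$-ring has a descent map to a Lubin--Tate theory.\\
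Section~\ref{sec-class} deduces the classification, and Section~\ref{sec-purity} gives the counterexample to purity.

\part{Descent for separable commutative algebras}

In this part we give a criterion for descent of separable algebras which does not require descent of modules, see Theorems~\ref{thm-descent} and~\ref{thm-criterion}.

\section{Preliminaries}\label{sec-prelim}

In this section we fix our terminology and collect some facts about dualizable algebras. A \emph{stable homotopy theory} is a presentably symmetric monoidal stable $\infty$-category, and a \emph{morphism} of such is a symmetric monoidal left adjoint. An object $X$ is \emph{faithful} if $X\otimes-$ is conservative, and $DX$ is its dual. An \emph{algebra} is an $\E_1$-algebra.

\begin{definition}
A stable homotopy theory is \emph{admissible} if it is generated by compact dualizable objects, one of which is faithful.
\end{definition}

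For $\Sp_{T(n)}$ and $\Sp_{K(n)}$, the localization of a finite spectrum of type $n$ is such a generator. If $\C$ is admissible, then so is $\Mod_A(\C)$ for every $A\in\CAlg(\C)$.

\begin{definition}
Let $T$ be an algebra and let $I_T\to\1$ be the fibre of its unit. An algebra $\Lambda$ is \emph{$T$-nilpotent} if the composite $I_T^{\otimes k}\to\1\to\Lambda$ is null for some $k$. The algebra $T$ is \emph{descendable} if $\1$ is $T$-nilpotent.
\end{definition}

Equivalently, $T$ is descendable if it generates $\C$ as a thick tensor ideal, see~\cite[Section 2]{Mathew18}. Both notions are preserved by morphisms.

\begin{lemma}\label{lem-F}
An admissible $\C$ contains an $\E_5$-algebra $F$ which is compact, dualizable and faithful. Any algebra $\Lambda$ receiving an algebra map from $F$ is compact as a module over itself.
\end{lemma}

\begin{proof}
Let $X$ be compact, dualizable and faithful, and let $v\colon I\to\1$ be the fibre of $\1\to X\otimes DX$. The cofibre of $v$ has a unital multiplication, so the cofibre $F$ of $v^{\otimes6}$ is an $\E_5$-algebra by~\cite[Theorem 1.5]{Burklund}. It is a finite extension of the objects $X\otimes DX\otimes I^{\otimes j}$, hence compact and dualizable. If $F\otimes N=0$, then $v^{\otimes 6}\otimes X\otimes N$ is both invertible and null, so $N=0$. Finally, $\Lambda$ is a retract of the compact $\Lambda$-module $\Lambda\otimes F$.
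\end{proof}

For an $\E_4$-algebra $\Lambda$ in $\C$, the $\infty$-category $\Mod_\Lambda=\Mod_\Lambda(\C)$ of left modules is $\E_3$-monoidal, functorially in $\Lambda$~\cite[Sections 4.8.5 and 5.1.2]{HA}. In particular its homotopy category is symmetric monoidal. An $\E_5$-algebra $T$ is an algebra in $\E_4$-algebras, so $T^{\otimes\bullet+1}$ is a cosimplicial $\E_4$-algebra.

\begin{lemma}\label{lem-modules}
Let $\Lambda$ be an $\E_4$-algebra and $T$ an $\E_5$-algebra. Suppose that $\Lambda$ is $T$-nilpotent, or that $T$ is dualizable and faithful. Then $\Mod_\Lambda\to\Tot\Mod_{\Lambda\otimes T^{\otimes\bullet+1}}$ is an $\E_3$-monoidal equivalence.
\end{lemma}

\begin{proof}
We argue as in~\cite[Proposition 3.22]{Mathew16}. The Beck--Chevalley conditions of~\cite[Corollary 4.7.5.3]{HA} hold because each coface $d^0$ is given by tensoring with $T$. So it suffices to show that $T\otimes-$ is conservative on $\Mod_\Lambda$ and preserves the totalization of each $N^\bullet$ for which $T\otimes N^\bullet$ is split. This is clear if $T$ is dualizable and faithful. In the other case, the underlying object of a $\Lambda$-module $N$ is naturally a retract of $(\1/I_T^{\otimes k})\otimes N$, which has a finite filtration with quotients $I_T^{\otimes j}\otimes T\otimes N$. This gives conservativity. It also shows that the $\Tot$-tower of $N^\bullet$ is pro-constant, so that its limit is preserved by all exact functors.
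\end{proof}

\begin{lemma}\label{lem-U}
For a dualizable algebra $B$ there is an idempotent commutative algebra $U_B$, compatible with morphisms, whose modules are the objects $N$ with $B\otimes N=0$. In particular, $B$ is faithful if and only if $U_B=0$.
\end{lemma}

\begin{proof}
Put $U_B=\colim_k(DI_B)^{\otimes k}$. The map $\1\to DI_B$ is null after tensoring with $B$, so $B\otimes U_B=0$. Its cofibre is a shift of the $B$-module $DB$, so $N\simeq U_B\otimes N$ whenever $B\otimes N=0$.
\end{proof}

Recall that $B\in\CAlg(\C)$ is a \emph{weak finite cover} if it becomes a finite product of direct factors of the unit over a faithful commutative algebra $A'$ such that $A'\otimes-$ preserves limits. Weak finite covers are classified by a profinite groupoid, and they agree with finite covers if $\1$ is compact~\cite[Section 6]{Mathew16}. They are separable and dualizable~\cite[Corollary 8.8]{NP}.

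Let $B$ be a dualizable separable commutative algebra, and let $B^{[0]}=\1$, $B^{[1]}=B$, $B^{[2]},\dots$ be its splitting tower~\cite{Balmer14},~\cite[Construction 5.3]{NP}. Its terms are dualizable and compatible with morphisms. We say that $B$ has \emph{constant rank $d$} if $B^{[d]}$ is faithful and $B^{[d+1]}=0$. By Lemma~\ref{lem-U} this is preserved by morphisms.

\begin{lemma}\label{lem-rank}
If $B$ has constant rank $d$, then $B^{[d]}\otimes B\simeq(B^{[d]})^{\times d}$. In general, $B$ is a weak finite cover if and only if $1\in\pi_0(\1)$ is a finite sum of orthogonal idempotents $e_d$ such that $B$ has constant rank $d$ over $\1[e_d^{-1}]$. These idempotents are unique.
\end{lemma}

\begin{proof}
The first claim is~\cite[Theorem 3.9(c)]{Balmer14}, and it shows that the condition is sufficient. Conversely, by the Galois correspondence a weak finite cover comes from a functor from a finite groupoid to finite sets. Sorting the components by cardinality, we may assume that $B$ becomes $\1^{\times d}$ over a faithful commutative algebra, and then $B$ has constant rank $d$. For uniqueness, note that if $B$ has two different constant ranks, then some $B^{[d]}$ is both faithful and zero, so $\1=0$.
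\end{proof}

\section{Separable algebras over \texorpdfstring{$\E_4$}{E4}-algebras}\label{sec-sep}

In this section we extend separable commutative algebras to bases which are only $\E_4$-algebras, and establish their two basic properties. We fix an admissible stable homotopy theory $\C$.

\begin{definition}
For an $\E_4$-algebra $\Lambda$ in $\C$, let $\Sep(\Lambda)\subseteq\Alg(\Mod_\Lambda)$ be the full subcategory of algebras $B$ which are dualizable and homotopy commutative, and whose multiplication $\mu\colon B\otimes B\to B$ has a section $\sigma$ as a map of bimodules.
\end{definition}

\begin{remark}
If $A$ is a commutative algebra, the forgetful functor
\[
\CAlg^\sep(\Mod_A^\dual)\to\Sep(A)
\]
is an equivalence. Indeed, Ramzi~\cite[Theorem B]{Ramzi} shows that a separable commutative algebra in the homotopy category has unique $\E_1$- and $\E_\infty$-refinements, and that the corresponding mapping spaces agree. We use this identification without comment.
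\end{remark}

For calculations in the homotopy category we use element notation, and write $e=\sum x_i\otimes y_i$ for $\sigma(1)$. Thus $\sum x_iy_i=1$ and $\sum bx_i\otimes y_i=\sum x_i\otimes y_ib$.

For algebras $B$ and $R$, the space $\Map_{\Alg}(B,R)$ is the space of $B$-$R$-bimodule structures on the right $R$-module $R$, by~\cite[Corollary 4.7.1.41]{HA}. Taking loops at a map $f$, we obtain a fibre sequence over the unit of $R$
\begin{equation}\label{eq-loops}
\Omega_f\Map_{\Alg}(B,R)\to\Map_{B\text{-}B}(B,R)\to\Map(\1,R).
\end{equation}

\begin{lemma}\label{lem-discrete}
The $\infty$-category $\Sep(\Lambda)$ is an ordinary category. For each of its objects, the space of bimodule sections of $\mu$ is contractible.
\end{lemma}

\begin{proof}
Let $B\in\Sep(\Lambda)$ and let $N$ be a bimodule. Since $B$ is a retract of the free bimodule, the homotopy groups of the spectrum of bimodule maps $B\to N$ are the image of the projector $z\mapsto\sum x_izy_i$ on $\pi_*N$. If $N=R$ is a homotopy commutative algebra under $B$, this projector is the identity, and~\eqref{eq-loops} shows that $\Map_{\Alg}(B,R)$ is discrete. If $N$ is the fibre of $\mu$, which is a summand of $B\otimes B$, the projector is $z\mapsto e\cdot z=e\cdot(\mu(z)\otimes1)=0$. This gives the second claim; compare~\cite[Lemma 6.2]{NP}.
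\end{proof}

\begin{proposition}\label{prop-sep-descent}
In the situation of Lemma~\ref{lem-modules} we have
\[
\Sep(\Lambda)\simeq\Tot\Sep(\Lambda\otimes T^{\otimes\bullet+1}).
\]
\end{proposition}

\begin{proof}
The formation of algebras and of bimodules commutes with limits of monoidal $\infty$-categories. So we must show that an algebra $B$ in $\Mod_\Lambda$ lies in $\Sep(\Lambda)$ if its base changes lie in $\Sep(\Lambda\otimes T^{\otimes\bullet+1})$. It is dualizable because duality data are unique~\cite[Section 4.6.1]{HA}. Its space of bimodule sections is a limit of contractible spaces by Lemma~\ref{lem-discrete}, so it is separable. Finally, the endomorphism $c(b)=\sum x_iby_i$ of $B$ satisfies $b'c(b)=c(b)b'$. It becomes the identity after the conservative base change to $\Lambda\otimes T$. Hence it is invertible and $B$ is homotopy commutative.
\end{proof}

A totalization of ordinary categories is a category of descent data, so it commutes with filtered colimits. We will use this repeatedly.

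\begin{proposition}\label{prop-finitary}
The functor $\Sep$ preserves filtered colimits of $\E_4$-algebras.
\end{proposition}

\begin{proof}
Let $\Lambda=\colim\Lambda_j$, and put $\M_j=\Mod_{\Lambda_j}$ and $\M=\Mod_\Lambda$. By Proposition~\ref{prop-sep-descent} applied to the algebra $F$ of Lemma~\ref{lem-F}, we may assume that these categories have compact units. Their compact and dualizable objects then coincide, and $\M^\omega=\colim\M_j^\omega$.

We first show that every $B\in\Sep(\Lambda)$ is compact in $\Alg(\M)$. A $B$-$R$-bimodule $N$ is compact if and only if it is compact as an $R$-module: one direction holds because $B$ is compact in $\M$, and the other because $N$ is a retract of $B\otimes N$. Hence $\Map_{\Alg}(B,R)$ is a fibre of the map from the space of compact $B$-$R$-bimodules to the space of compact $R$-modules. Both spaces commute with filtered colimits in $R$, which proves the claim. The same holds over each $\Lambda_j$, so $\colim\Sep(\Lambda_j)\to\Sep(\Lambda)$ is fully faithful.

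Next, $\colim\Alg(\M_j)^\omega\to\Alg(\M)^\omega$ is an equivalence. Indeed, it is fully faithful, it preserves finite colimits, its source is idempotent complete~\cite[Lemma 7.3.5.16]{HA}, and its image contains the free algebras on compact objects. So a given $B\in\Sep(\Lambda)$ is the base change of a compact algebra $B_j$ in some $\M_j$. We show that $B_j\in\Sep(\Lambda_j)$ after enlarging $j$, which we do freely.

The fibre of the multiplication of $B_j$ corepresents derivations~\cite[Theorem 7.3.5.1]{HA}, so it is a compact bimodule. Therefore $B_j$ is a compact bimodule, and the section $\sigma$ is defined over $\Lambda_j$.

Choose $N\in\M_j^\omega$ with base change $B$. Since $B_j$ is a compact algebra, the regular representation of $B$ comes from a map $B_j\to\End(N)$. Let $\lambda\colon B_j\to\1$ be its composite with the trace. Over $\Lambda$, writing $\sum b_l\otimes b_l^*$ for the coevaluation of $B$, we have
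\[
\textstyle\sum x_i\lambda(y_i)=\sum x_i\,b_l^*(y_ib_l)=\sum b_lx_i\,b_l^*(y_i)=\sum y_ix_i=1.
\]
As the unit is compact, $\sum x_i\lambda(y_i)=1$ already holds in $B_j$. Moreover $e$ lifts to $V\otimes B_j$ for some map $V\to B_j$ with $V$ compact. The formula
\[
\textstyle b=\sum bx_i\lambda(y_i)=\sum x_i\lambda(y_ib)
\]
now factors the identity of $B_j$ through $V$. So $B_j$ is compact in $\M_j$, hence dualizable. Then $B_j\otimes B_j$ is compact too, and $B_j$ is homotopy commutative for large $j$.
\end{proof}

\section{Descent maps and asymptotic descendability}\label{sec-descent}

In this section we combine the two preceding propositions into a descent theorem. We continue to assume that $\C$ is admissible.

\begin{definition}
A map $A\to T$ in $\CAlg(\C)$ is a \emph{descent map} if for every commutative $A$-algebra $A'$ we have $\Sep(A')\simeq\Tot\Sep(A'\otimes_AT^{\otimes_A\bullet+1})$.
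\end{definition}

\begin{lemma}\label{lem-closure}
If $T$ is descendable, or dualizable and faithful, in $\Mod_A$, then $A\to T$ is a descent map. Descent maps are closed under base change, under composition, and under filtered colimits and coproducts of commutative $A$-algebras.
\end{lemma}

\begin{proof}
The first claim is Proposition~\ref{prop-sep-descent}. Base change is built into the definition, and closure under composition is a formal property of universal descent~\cite[Lemma 3.1.2]{LZ}. Filtered colimits are covered by Proposition~\ref{prop-finitary}. Coproducts follow from the other three cases.
\end{proof}

\begin{proposition}\label{prop-detect}
Let $A\to T$ be a descent map.
\begin{itemize}
\item[(a)] The idempotents of $\pi_0A$ correspond to the idempotents of $\pi_0T$ whose two images in $\pi_0(T\otimes_AT)$ agree. In particular, a commutative $A$-algebra $A'$ with $A'\otimes_AT=0$ is zero.
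\item[(b)] An algebra $B\in\Sep(A)$ is a weak finite cover if $B\otimes_AT$ is one.
\end{itemize}
\end{proposition}

\begin{proof}
Idempotents are the maps $A\times A\to A$ in $\Sep(A)$, which gives (a). For (b), the idempotents $e_d$ attached to $B\otimes_AT$ by Lemma~\ref{lem-rank} have equal images in $\pi_0(T\otimes_AT)$, by uniqueness. They descend to $A$, so we may assume that $B\otimes_AT$ has constant rank $d$. Then the commutative algebras $B^{[d+1]}$ and $U_{B^{[d]}}$ vanish over $T$. They vanish by (a), so $B$ has constant rank $d$.
\end{proof}

\begin{definition}
A commutative algebra $T$ in a stable homotopy theory is \emph{asymptotically descendable} if there is a sequence $L_1\to L_2\to\cdots$ of descendable $\E_5$-algebras whose colimit is $T$-nilpotent.
\end{definition}

This property is preserved by morphisms of stable homotopy theories.

\begin{theorem}\label{thm-descent}
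If $T$ is asymptotically descendable in $\Mod_A(\C)$, then $A\to T$ is a descent map.
\end{theorem}

\begin{proof}
Replacing $\C$ by $\Mod_{A'}(\C)$, it suffices to show $\Sep(\1)\simeq\Tot\Sep(T^{\otimes\bullet+1})$. Put $L=\colim L_j$. For every $\E_4$-algebra $\Lambda$, Propositions~\ref{prop-sep-descent} and~\ref{prop-finitary} give
\[
\Sep(\Lambda)\simeq\colim_j\Tot\Sep(\Lambda\otimes L_j^{\otimes\bullet+1})\simeq\Tot\Sep(\Lambda\otimes L^{\otimes\bullet+1}).
\]
Each $L^{\otimes q+1}$ is $T$-nilpotent. Using Proposition~\ref{prop-sep-descent} once more, we obtain compatible equivalences
\[
\Sep(\1)\simeq\lim_{[q]}\Sep(L^{\otimes q+1})\simeq\lim_{[q],[r]}\Sep(L^{\otimes q+1}\otimes T^{\otimes r+1})\simeq\lim_{[r]}\Sep(T^{\otimes r+1}).\qedhere
\]
\end{proof}

\section{Vanishing lines and descendable \texorpdfstring{$\E_m$}{Em}-algebras}\label{sec-lines}

In this section we give a criterion for asymptotic descendability. Fix $m\geq1$. For a map $\alpha\colon J\to\1$, let $\1\mm\alpha$ be the free $\E_m$-algebra on the pointed object $\1\to\mathrm{cofib}(\alpha)$. This construction commutes with morphisms of stable homotopy theories and with filtered colimits in $J$.

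\begin{lemma}\label{lem-cells}
Let $\alpha\colon\Sigma^{-m-1}Q\to\1$ and $\1\to Y$ be maps in a stable homotopy theory. Suppose there is a constant $c$ such that $[\Sigma^{-s}Q^{\otimes N},Y]=0$ whenever $s>N+c$. Then $I_{\1\mm\alpha}^{\otimes k}\to\1\to Y$ is null for $k\gg0$.
\end{lemma}

\begin{proof}
Form the free $\E_m$-algebra on the pointed filtered object $\1\to\mathrm{cofib}(\alpha)=\mathrm{cofib}(\alpha)=\cdots$. Taking the colimit and taking the associated graded are both morphisms. We thus obtain an exhaustive filtration of $\1\mm\alpha$ which starts with $\1$ and has quotients
\[
\big(\mathrm{Conf}_N(\mathbb{R}^m)_+\otimes(\Sigma^{-m}Q)^{\otimes N}\big)_{h\Sigma_N},\qquad N\geq1.
\]
The space $\mathrm{Conf}_N(\mathbb{R}^m)/\Sigma_N$ is equivalent to a finite complex of dimension at most $(m-1)(N-1)$, see the proof of~\cite[Lemma 2.6]{Burklund}. So $I_{\1\mm\alpha}$ has an exhaustive $\mathbb{N}$-indexed filtration with quotients $\Sigma^{-s}Q^{\otimes N}$, where
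\[
s\geq mN+1-(m-1)(N-1)=N+m.
\]
Its $k$th tensor power has such a filtration with $s\geq N+km$. If $km>c$, then a nullhomotopy of a map to $Y$ extends from each stage of the filtration to the next, and hence to the colimit.
\end{proof}

\begin{notation}
Let $R$ be a commutative algebra in $\Z$-graded spectra. We call the grading the \emph{weight}, and write $R(w)$ for the shift of $R$ by $w$. Let $T$ be a commutative $R$-algebra. For the rest of this section tensor products are taken over $R$, and $T^\bullet=T^{\otimes\bullet+1}$. An $R$-module is \emph{finite even} if it has a finite filtration with quotients $\Sigma^tR(w)$, with $t$ even. An $R$-module $M$ is \emph{convergent} if, in each weight, the connectivity of $I_T^{\otimes q}\otimes M$ tends to infinity with $q$.
\end{notation}

\begin{theorem}\label{thm-criterion}
Let $a\in\{0,1\}$ and assume the following.
\begin{itemize}
\item[(i)] $R$ is convergent and $\pi_*T^\bullet$ is concentrated in even degrees.
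\item[(ii)] $T$ is the colimit of a sequence of modules $R\to T_1\to T_2\to\cdots$ such that each $T_l/R$ is finite even.
\item[(iii)] For every $d\geq1$ there are a convergent descendable $R$-algebra $Y$ and a constant $c$ such that $H^s(\pi_t(T^\bullet\otimes Y)_w)=0$ whenever $at+w<ds-c$.
\end{itemize}
Let $v_l\colon I_l\to R$ be the fibre of $R\to T_l$. Then the $\E_m$-algebra $R\mm v_l^{\otimes m+1}$ is descendable for all $l$ and $m$. In particular, $T$ is asymptotically descendable.
\end{theorem}

\begin{proof}
For an $R$-module $M$, define a filtered graded spectrum by
\[
\Gamma^k(M)=\Tot\tau_{\geq k}(T^\bullet\otimes M),\qquad k\in\Z.
\]
This is the usual filtered model for synthetic spectra, compare~\cite{GIKR}. The functor $\Gamma$ is lax symmetric monoidal. Let $\SS$ be the stable homotopy theory of $\Gamma(R)$-modules in filtered graded spectra, and let $\re$ denote the colimit as $k\to-\infty$.

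Suppose that $M$ is convergent. The fibre of $M\to\Tot_q(T^\bullet\otimes M)$ is $I_T^{\otimes q+1}\otimes M$, so $M\simeq\Tot(T^\bullet\otimes M)$. Truncation commutes with passing to the normalized terms of a cosimplicial spectrum, as these are retracts. So in each weight the layers of the $\Tot$-tower of $\Gamma^k(M)$ become highly connected, uniformly in $k$. It follows that $\re\Gamma(M)\simeq M$, and that there is a strongly convergent spectral sequence
\begin{equation}\label{eq-ss}
H^s(\pi_t(T^\bullet\otimes M)_w),\ t\geq k\quad\Longrightarrow\quad\pi_{t-s}\Gamma^k(M)_w.
\end{equation}
In particular $\re$ is a morphism $\SS\to\Mod_R$.

The object $S(t,w)=\Gamma(\Sigma^tR(w))$ is the free $\Gamma(R)$-module on a class of degree $t$, filtration $t$ and weight $w$. We call $at+w$ its \emph{size}. Sizes add under tensor products. By (i), a cofibre sequence of finite even modules induces short exact sequences on $\pi_*(T^q\otimes-)$, so $\Gamma$ preserves it. Put $P=T_l/R$. Then $\Gamma(P)$ is a finite extension of objects $S(t,w)$, say of size at most $b$ with $b\geq1$. Moreover there is a boundary map $v\colon\Sigma^{-1}\Gamma(P)\to\1$ in $\SS$ with $\re(v)=v_l$. We set
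\[
Q=\Gamma(P)^{\otimes m+1},\qquad\alpha=v^{\otimes m+1}\colon\Sigma^{-m-1}Q\to\1,\qquad d=(m+1)b,
\]
and choose $Y$ and $c$ as in (iii).

By~\eqref{eq-ss}, the group $[\Sigma^{-s}S(t,w),\Gamma(Y)]=\pi_{t-s}\Gamma^t(Y)_w$ is built from subquotients of $H^{s+j}(\pi_{t+j}(T^\bullet\otimes Y)_w)$ with $j\geq0$. Since $a\leq d$, these all vanish if $at+w<ds-c$. Now $Q^{\otimes N}$ is a finite extension of objects $S(t,w)$ of size at most $dN$. Hence $[\Sigma^{-s}Q^{\otimes N},\Gamma(Y)]=0$ for $s>N+c/d$, and Lemma~\ref{lem-cells} applies.

Put $L_l=R\mm v_l^{\otimes m+1}$. Applying $\re$, we find that $I_{L_l}^{\otimes k}\to R\to Y$ is null for some $k$. So $I_{L_l}^{\otimes k}\to R$ factors through $I_Y\to R$, of which a tensor power is null. This shows that $L_l$ is descendable. Finally, $\colim L_l$ is the free $\E_m$-algebra on a nullhomotopy of $I_T^{\otimes m+1}\to R$, so it is $T$-nilpotent. The case $m=5$ gives the last claim.
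\end{proof}

\part{Applications: separable algebras in chromatic homotopy theory}

In this part we apply Theorem~\ref{thm-criterion} twice. For the sphere spectrum the size of a cell is its dimension, and for a free $K(n)$-local algebra it is its weight. We then combine the two results to classify separable algebras.

\section{Complex cobordism}\label{sec-MU}

In this section we prove Theorems~\ref{A} and~\ref{C}. The following input is due to Hopkins and Smith and rests on a construction of Smith, see~\cite{HPS},~\cite{Mathew18} and~\cite[Chapter 6]{Ravenel}. We include a proof of the form we need.

\begin{lemma}\label{lem-smith}
For every prime $p$ and every $d\geq1$ there are a nonzero finite $p$-local spectrum $X$ with even cells and a constant $c$ such that
\[
\Ext^{s,t}_{\BP_*\BP}(\BP_*,\BP_*(X\otimes DX))=0\qquad\text{for }t<ds-c.
\]
\end{lemma}

\begin{proof}
Let $P_*=\BP_*\BP/(p,v_1,\dots)=\F_p[\xi_1,\xi_2,\dots]$, and consider the finite quotient Hopf algebra $Q_*=P_*/(\xi_1^{p^r},\xi_2^{p^{r-1}},\dots,\xi_r^p,\xi_{r+1},\dots)$. Choose $r$ so large that $P_*\to Q_*$ is bijective in degrees less than $d$.

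The group scheme $\Spec Q_*$ acts faithfully on $V=H_*(\mathbb{CP}^{p^r};\F_p)$, so it is a closed subgroup of the $r$th Frobenius kernel of $\mathrm{GL}(V)$. The $r$th Steinberg module is injective over this kernel~\cite[II.10.2]{Jantzen}, and hence over $Q_*$. It is an indecomposable tilting module whose highest weight is a partition with distinct parts. It is therefore a summand of some $V^{\otimes N}$~\cite[Section 4]{Erdmann}. By Schur--Weyl duality this summand is cut out by an idempotent of $\F_p[\Sigma_N]$, which lifts to $\Z_{(p)}[\Sigma_N]$ because $\mathbb{Q}$ is a splitting field for $\Sigma_N$. Let $X$ be the corresponding retract of $(\Sigma^\infty_+\mathbb{CP}^{p^r})_{(p)}^{\otimes N}$, and put $Y=X\otimes DX$. Then $H_*(Y;\F_p)$ is injective over $Q_*$, and lies in degrees $\geq-c$ for some $c$.

Let $M$ be a $P_*$-comodule in degrees $\geq b$ which is injective over $Q_*$, say $M\cong Q_*\otimes M_0$. The projection $M\to M_0$ is adjoint to a map of $P_*$-comodules $M\to P_*\otimes M_0$, which is split injective over $Q_*$. The cokernel lies in degrees $\geq b+d$, and it is injective over $Q_*$ because $P_*$ is. By iteration, $\Ext_{P_*}^{s,t}(\F_p,M)=0$ for $t<b+ds$.

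Filter $\BP_*(Y)/p$ by the powers of $(v_1,v_2,\dots)$. This filtration is finite in each degree. Its quotients are tensor products of $H_*(Y;\F_p)$ with non-negatively graded $P_*$-comodules, so the previous paragraph applies to them with $b=-c$. This gives the vanishing for $\BP_*(Y)/p$. It follows for $\BP_*(Y)$, whose $\Ext$-groups are finitely generated over $\Z_{(p)}$.
\end{proof}

\begin{proposition}\label{prop-MU}
Theorem~\ref{thm-criterion} applies with $a=1$ to $R=\Sph$ and $T=\MU$, placed in weight zero. In particular, $\MU$ is asymptotically descendable in $\Sp$.
\end{proposition}

\begin{proof}
Since $I_{\MU}$ is $1$-connective, all bounded below spectra are convergent. Conditions (i) and (ii) hold because $\MU$ has even cells, finitely many in each dimension. Given $d$, let $N$ be the product of the primes $p$ with $2(p-1)<d$. Choose $X_p$ as in Lemma~\ref{lem-smith} and put
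\[
Y=\Sph[1/N]\times\prod_{p\mid N}X_p\otimes DX_p.
\]
The groups in (iii) form the Adams--Novikov $E_2$-term of $Y$. For the first factor they vanish when $t<ds$, since at a prime $p$ the normalized cobar complex of $\BP_*\BP$ vanishes for $t<2(p-1)s$. The lemma covers the other factors. By the thick subcategory theorem~\cite{HS}, the thick ideal generated by $Y$ contains $\Sph_{(p)}$ for $p\mid N$. So it contains the cofibre of $\Sph\to\Sph[1/N]$, and hence $\Sph$. Thus $Y$ is descendable.
\end{proof}

\begin{corollary}\label{cor-quotient}
If $J$ is a finite spectrum and $\alpha\colon J\to\Sph$ has Adams--Novikov filtration greater than $m$, then the $\E_m$-ring $\Sph\mm\alpha$ is descendable.
\end{corollary}

\begin{proof}
The map $\alpha$ lifts to $I_{\MU}^{\otimes m+1}$, and so to some $I_l^{\otimes m+1}$. Hence $\Sph\mm\alpha$ maps to the descendable algebra $\Sph\mm v_l^{\otimes m+1}$.
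\end{proof}

\begin{theorem}\label{thm-MU}
In every admissible stable homotopy theory $\C$, the map $\1\to\1\otimes\MU$ is a descent map. Moreover
\[
\CAlg^\wcov(\C)\simeq\Tot\CAlg^\wcov(\Mod_{\MU^{\otimes\bullet+1}}(\C)).
\]
\end{theorem}

\begin{proof}
Transport Proposition~\ref{prop-MU} along the morphism $\Sp\to\C$, and apply Theorem~\ref{thm-descent} and Proposition~\ref{prop-detect}(b).
\end{proof}

\begin{corollary}\label{cor-telescope}
For every $\E_\infty$-ring $A$, the functors
\[
\Mod_{L_n^fA}\to\Mod_{L_nA}\qquad\text{and}\qquad\Mod_{L_{T(n)}A}(\Sp_{T(n)})\to\Mod_{L_{K(n)}A}(\Sp_{K(n)})
\]
induce equivalences on dualizable separable commutative algebras and on weak finite covers.
\end{corollary}

\begin{proof}
On $\MU$-modules we have $L_n^f=L_n$ and $L_{T(n)}=L_{K(n)}$, see~\cite[Section 1]{Hovey}. So both functors induce equivalences on modules over each $\MU^{\otimes q+1}$. Now apply Theorem~\ref{thm-MU} to their sources and targets.
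\end{proof}

\begin{example}
By~\cite[Theorems 10.9 and 10.15]{Mathew16}, it follows that the weak Galois group of $\Sp_{T(n)}$ is the extended Morava stabilizer group, and that the Galois group of $L_n^f\Sph$ is the \'etale fundamental group of $\Z_{(p)}$, for all $n\geq1$.
\end{example}

\begin{remark}
Dualizability cannot be dropped from Theorem~\ref{A}. For $n\geq2$, the map of separable algebras $L_n^f\Sph\to L_n\Sph$ is not invertible~\cite{BHLS}, but it becomes so over $\MU$.
\end{remark}

\section{Descent maps to Lubin--Tate theories}\label{sec-LT}

In this section we show that every $T(n)$-local $\E_\infty$-ring has a descent map to a Lubin--Tate theory. We follow the small object argument of~\cite[Section 5]{BSY}, which uses three maps that detect nilpotence. We prove that two of them are descent maps. The third one cuts the affine line into the origin and its complement, so it is not a descent map, and we replace it.

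Fix a prime $p$ and $n\geq1$. Let $k=\F_{p^n}$, let $E$ be the Lubin--Tate theory of the Honda formal group of height $n$, let $\m=(p,u_1,\dots,u_{n-1})\subseteq\pi_0E$, and put $K=E/\m$. We work in $\C=\Sp_{T(n)}$, where $E$-modules are automatically $K(n)$-local. We write $E\{z_j\}$ for the free commutative $E$-algebra in $\C$ on a class of degree $j$.

\begin{recollection}\label{rec}
We use the following known results.
\begin{itemize}
\item[(a)] There is a fully faithful functor $B\mapsto E(B)$ from perfect $k$-algebras to commutative $E$-algebras, with $\pi_*E(B)\cong W(B)\llbracket u_1,\dots,u_{n-1}\rrbracket[u^{\pm1}]$. It has the right adjoint $R\mapsto R^\flat=\lim_{x\mapsto x^p}\pi_0(R)/\m$, and modulo $\m$ the counit is the projection $R^\flat\to\pi_0(R)/\m$. Moreover $E(k[t^{1/p^\infty}])$ is the monoid algebra of $\mathbb{N}[1/p]$. See~\cite[Section 2]{BSY}.
\item[(b)] For a commutative $E$-algebra $R$, the ring $\pi_0R$ is an algebra over Rezk's monad $\TT$ of power operations~\cite{Rezk}. For a $\TT$-algebra $S$ and a perfect $k$-algebra $B$, reduction modulo $\m$ is a bijection from $\TT$-algebra maps $S\to\pi_0E(B)$ to $k$-algebra maps $S/\m\to B$. See~\cite[Section 3]{BSY}.
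\item[(c)] The weight $w$ summand $L_{K(n)}(E\otimes(S^j)^{\otimes w}_{h\Sigma_w})$ of $E\{z_j\}$ is a finite free $E$-module, which is even if $j$ is even. The ring $\pi_0E\{z_0\}$ is the completion of the free $\TT$-algebra on $z_0$. Its reduction $Q=\bigoplus_wK_0(B\Sigma_w)$ modulo $\m$ is a polynomial $k$-algebra on homogeneous generators. See~\cite{Strickland98} and~\cite{Rezk}.
\end{itemize}
\end{recollection}

\begin{proposition}\label{prop-odd}
The augmentation $E\{z_1\}\to E$ is a descent map.
\end{proposition}

\begin{proof}
Let $R$ be the graded $\E_\infty$-ring formed by the weight summands of $E\{z_1\}$, and let $T=R_0=E$. We verify the hypotheses of Theorem~\ref{thm-criterion} with $a=0$. The claim then follows from Theorem~\ref{thm-descent}, after summing over the weights and localizing.

The module $I_T$ lies in positive weights, so $R$ is convergent. In each weight, the bar construction $H=T\otimes_RT$ is a finite colimit of perfect $E$-modules, so it is $K(n)$-local. Hence $H$ is the graded form of $E\{z_2\}$. In each weight it is even and finite free, and $\pi_*T^\bullet$ is the cobar complex of the Hopf algebra $\pi_*H$. This proves (i).

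For (ii), put $T_0=R$. Suppose we have a map $T_l\to T$ which is an equivalence in weights $\leq l$, where $T_l$ has cells in weights $\leq l$. Its cofibre $C$ satisfies $C_{l+1}\simeq(T\otimes_RC)_{l+1}\simeq H_{l+1}$. We obtain $T_{l+1}$ by attaching finitely many even cells of weight $l+1$, one for each element of a basis of $H_{l+1}$.

We prove (iii) with $Y=R$. The comultiplication of $H$ is induced by the diagonal $S^2\to S^2\oplus S^2$, so its components are the transfers for the subgroups $\Sigma_i\times\Sigma_{w-i}\subseteq\Sigma_w$. The spectrum $(S^2)^{\otimes w}_{h\Sigma_w}$ is the Thom spectrum of the complex permutation representation. So the Thom isomorphism identifies the graded dual of the coalgebra $\pi_0(H)/\m$ with $\bigoplus_wK^0(B\Sigma_w)$ under the transfer product. By $K(n)$-local duality for finite groups~\cite{Strickland00}, this is the polynomial algebra $Q$.

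Modulo $\m$, the cohomology of the cobar complex is therefore $\Ext_Q(k,k)[u^{\pm1}]$. Here $\Ext_Q(k,k)$ is an exterior algebra on classes of cohomological degree one, finitely many in each weight. If $N$ of these have weight less than $d$, then a nonzero product of $s$ of them has weight at least $d(s-N)$. So the cohomology modulo $\m$ vanishes for $w<ds-dN$. In each weight and internal degree, the normalized cobar complex is a bounded complex of finite free $\pi_0E$-modules. By Nakayama's lemma the same vanishing holds before reduction.
\end{proof}

Let $P$ be the colimit perfection of $Q$. By Recollection~\ref{rec}(b), the inclusion $Q\to P$ lifts to a $\TT$-algebra map $\pi_0E\{z_0\}\to\pi_0E(P)$. The image of $z_0$ determines a map $g\colon E\{z_0\}\to E(P)$, which realizes this lift by Recollection~\ref{rec}(c).

\begin{lemma}\label{lem-even}
The map $g$ is descendable.
\end{lemma}

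\begin{proof}
The monomials with exponents in $[0,1)$ form a basis of $P$ over $Q$ which contains $1$. Lifting it, we write $E(P)$ as a $K(n)$-local sum of copies of $E\{z_0\}$, with $g$ the inclusion of a summand.
\end{proof}

\begin{lemma}\label{lem-nil}
Let $R$ be a commutative $E$-algebra and let $x$ lie in the kernel of $R^\flat\to\pi_0(R)/\m$. Then there is a descent map $R\to R'$ such that $x$ maps to zero in $R'^\flat$.
\end{lemma}

\begin{proof}
By adjunction $x$ gives a map $\Sph[\mathbb{N}[1/p]]\to R$ under which $t$ maps into $\m\pi_0R$. For $\epsilon=p^{-j}$, collapsing the elements $\geq\epsilon$ of $\mathbb{N}[1/p]$ gives a pointed commutative monoid. By base change we obtain a commutative $R$-algebra $R/t^\epsilon$, whose underlying module is the cofibre of $t^\epsilon$. It is dualizable. It is also faithful: if $N/t^\epsilon=0$, then $t$ acts on $\pi_*(K\otimes_EN)$ both invertibly and nilpotently, so $N=0$. By Lemma~\ref{lem-closure}, the map $R\to R'=\colim_jR/t^{p^{-j}}$ is a descent map. It kills all roots of $t$, and hence $x$.
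\end{proof}

\begin{theorem}\label{thm-LT}
Every $T(n)$-local $\E_\infty$-ring $A$ has a descent map $A\to E(B)$ with $B$ a perfect $k$-algebra. If $A$ is an $E$-algebra, the map can be chosen $E$-linear.
\end{theorem}

\begin{proof}
The map $A\to A\otimes\MU$ is a descent map by Theorem~\ref{thm-MU}. Modules over its target are $K(n)$-local, and $E$ is descendable in $\Sp_{K(n)}$~\cite[Proposition 10.10]{Mathew16}. So $A\to A\otimes\MU\otimes E$ is a descent map, and we may assume that $A$ is an $E$-algebra.

We define $R_\beta$ for $\beta\leq\omega_1$, starting with $R_0=A$ and taking colimits at limit ordinals. Let $R_{\beta+1}$ be the coproduct of the following commutative $R_\beta$-algebras:
\begin{itemize}
\item a base change of $E\{z_1\}\to E$ for each element of $\pi_1R_\beta$;
\item a base change of $g$ for each element of $\pi_0R_\beta$;
\item the algebra of Lemma~\ref{lem-nil} for each element of $\ker(R_\beta^\flat\to\pi_0(R_\beta)/\m)$.
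\end{itemize}
Put $R=R_{\omega_1}$ and $B=R^\flat$. By the three preceding results and Lemma~\ref{lem-closure}, $A\to R$ is a descent map.

Homotopy groups and the functor $(-)^\flat$ commute with $\omega_1$-filtered colimits of $K(n)$-local $E$-algebras. Hence $\pi_1R=0$, the counit $\pi_0E(B)\to\pi_0R$ is surjective, and $B\to\pi_0(R)/\m$ is injective. The last map is the reduction of the counit, so it is bijective. By Recollection~\ref{rec}(b), its inverse lifts to a $\TT$-algebra map $\pi_0R\to\pi_0E(B)$, which is left inverse to the counit. Therefore $E(B)\to R$ is an equivalence.
\end{proof}

\section{\texorpdfstring{$T(n)$-local $\E_\infty$-rings}{T(n)-local E-infinity rings}}\label{sec-class}

In this section we prove Theorem~\ref{B}, keeping the notation of Section~\ref{sec-LT}. Let $\LT\subseteq\CAlg(\Sp_{T(n)})$ be the full subcategory spanned by the rings $E(B)$. The ideal $\m\pi_0E(B)$ is the $n$th Landweber ideal of the formal group, so every map in $\LT$ induces a map of the underlying perfect rings. Finite \'etale $B$-algebras lift uniquely to the complete ring $\pi_0E(B)$, and then to $E(B)$ by~\cite[Theorem 7.5.4.2]{HA}. This gives a fully faithful functor $\Cov_B\to\Sep(E(B))$ which is natural on $\LT$ and takes values in weak finite covers.

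\begin{proposition}\label{prop-perfect}
For every perfect $k$-algebra $B$ we have $\Cov_B\simeq\Sep(E(B))$.
\end{proposition}

\begin{proof}
If $B$ is a field, this is due to Naumann and Pol~\cite[Lemma 12.1 and Theorem 12.5]{NP}. In general, let $M\in\Sep(E(B))$. For $x\in\Spec B$ with residue field $\kappa$, let $d(x)$ be the rank of the finite \'etale algebra obtained from $M$ over $E(\kappa)$.

We claim that $d$ is locally constant. The compact module $K\otimes_EM$ is a retract of a finite extension of, say, $r$ shifts of $K\otimes_EE(B)$. Hence $d(x)\leq r$ for all $x$. Choose $j$ with $p^j>r$, and consider the image in $W_j(B)$ of the trace of the identity of $M$. At $x$ it specializes to $d(x)\in\Z/p^j=W_j(\F_p)$. Since $B$ is reduced, its Witt components satisfy $b^p=b$, so they are locally constant. This proves the claim, and we may assume that $d$ is constant.

By Theorem~\ref{thm-LT} and Proposition~\ref{prop-detect}(a), every nonzero commutative $E(B)$-algebra maps to $E(L)$ for some perfect field $L$ over $B$. The algebras $M^{[d+1]}$ and $U_{M^{[d]}}$ vanish over every such $E(L)$, so they are zero. Thus $M^{[d]}$ is dualizable and faithful, and it splits $M$ by Lemma~\ref{lem-rank}. Applying Theorem~\ref{thm-LT} to $M^{[d]}$, we obtain a descent map $E(B)\to E(B')$ over which $M$ is a product of copies of the unit. As $E(-)$ preserves pushouts, $M$ is given by a descent datum in $\Tot\Cov_{B'^{\otimes_B\bullet+1}}$.

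It remains to see that this descent datum is effective in $\Cov_B$. Finite \'etale algebras satisfy descent for the arc-topology~\cite[Section 5]{BM}, so it suffices to show that $B\to B'$ is an arc-cover. Let $V$ be a valuation ring of rank at most one over $B$, which we may take to be perfect, and put $C=V\otimes_BB'$. We must show that $\Spec C\to\Spec V$ is surjective and, in rank one, that some point of the generic fibre specializes into the closed fibre. Surjectivity follows from Proposition~\ref{prop-detect}(a) applied to the residue fields of $V$. If there were no such specialization, the generic fibre would be a quasi-compact open set stable under specialization, hence closed. Its idempotent would have equal images in $C\otimes_VC$. It would then descend to $V$ by Proposition~\ref{prop-detect}(a), although $\Spec V$ is connected.
\end{proof}

\begin{theorem}\label{thm-class}
Let $A$ be a $T(n)$-local $\E_\infty$-ring. Then every object of $\Sep(A)$ is a weak finite cover, and base change induces an equivalence
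\[
\Sep(A)\simeq\lim_{E(B)\in\LT_{A/}}\Cov_B.
\]
If $A$ is $K(n)$-local, the same holds in $\Mod_A(\Sp_{K(n)})$.
\end{theorem}

\begin{proof}
Choose a descent map $A\to U$ with $U\in\LT$, and let $U^\bullet$ be its \v{C}ech nerve. The first claim follows from Propositions~\ref{prop-perfect} and~\ref{prop-detect}(b), and the last will follow from Corollary~\ref{cor-telescope}.

Let $\Phi(A)$ be the category of compatible families $(M_V\in\Sep(V))_{V\in\LT_{A/}}$. By Proposition~\ref{prop-perfect} we must show that $\rho_A\colon\Sep(A)\to\Phi(A)$ is an equivalence. This is clear for $A\in\LT$. In general, $\rho_A$ is faithful because $\Sep(A)\to\Sep(U)$ is.

The functor $\Phi(A)\to\Phi(U)$ is faithful as well. Indeed, given $V\in\LT_{A/}$, choose a descent map $V\otimes_AU\to W$ with $W\in\LT$. Then $V\to W$ is a descent map, so the $V$-component of a morphism is determined by its $W$-component.

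Now let $\phi\colon\rho_AM\to\rho_AM'$ be given. The two base changes of $\phi_U$ to $U^1$ agree, because $\rho_{U^1}$ is faithful. So $\phi_U$ descends to a map $f\colon M\to M'$, and $\rho_Af=\phi$ by the previous paragraph. Hence $\rho$ is fully faithful for all rings.

Finally let $(M_V)\in\Phi(A)$. Its image in $\Tot\Phi(U^\bullet)$ lies in the full subcategory $\Tot\Sep(U^\bullet)\simeq\Sep(A)$, since $\rho_U$ is an equivalence. Let $M\in\Sep(A)$ be the resulting object. For each $V$, full faithfulness of $\rho$ identifies the images of $M_V$ and $V\otimes_AM$ in $\Tot\Sep(V\otimes_AU^\bullet)\simeq\Sep(V)$. These identifications are natural in $V$, so $(M_V)\cong\rho_AM$.
\end{proof}

\begin{example}
Let $A$ be an $E$-algebra. For $V\in\LT_{A/}$, with its induced $E$-algebra structure, the counit $E(V^\flat)\to V$ is an equivalence, as one checks modulo $\m$. So the theorem identifies $\Sep(A)$ with the category of finite \'etale algebras on the functor
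\[
X_A(B)=\Map_{\CAlg_E}(A,E(B))
\]
on perfect $k$-algebras. Only the $1$-truncation of $X_A$ matters here. For $A=E\{z_j\}$ we have $X_A(B)=\Omega^{\infty+j}E(B)$, and $\pi_0E(-)$ is corepresented by $P$. If $j$ is even, then $\tau_{\leq1}X_A=\Spec P$, and $A$ has the Galois group of the infinite-dimensional affine space $\Spec Q$. If $j$ is odd, then $\tau_{\leq1}X_A$ is the classifying prestack of a geometrically connected group scheme, and $A$ has the Galois group of $k$.
\end{example}

\section{A counterexample to purity}\label{sec-purity}

In this section we show that the invariance in Corollary~\ref{cor-telescope} does not extend to lower heights. Mathew~\cite[Section 10.3]{Mathew16} conjectured that $A\to L_1A$ induces an isomorphism of Galois groups for every $L_n$-local $\E_\infty$-ring $A$, by analogy with Zariski--Nagata purity. Classically, purity in codimension two fails for complete intersections, and we realize such a failure.

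\begin{theorem}\label{thm-purity}
Let $E$ be a Lubin--Tate theory of height two over an algebraically closed field of characteristic $p$, and let $A=E^{BC_{p^2}}$. Then the Galois group of $\Mod_A$ is a quotient of $C_{p^2}$, while the Galois group of $\Mod_{L_1A}$ surjects onto $\Z/\ell$ for every prime $\ell$.
\end{theorem}

\begin{proof}
By~\cite[Corollary 5.4.4]{HL} there is a symmetric monoidal equivalence
\[
\Mod_A(\Sp_{K(2)})\simeq\Fun(BC_{p^2},\Mod_E(\Sp_{K(2)})),
\]
and $\Perf_A$ is a full subcategory of the left hand side. By Proposition~\ref{prop-perfect}, the Galois category of $\Mod_A$ therefore embeds fully faithfully into finite $C_{p^2}$-sets. This gives the first claim.

The ring $R=\pi_0A=\pi_0E\llbracket x\rrbracket/[p^2](x)$ is local and finite free over $\pi_0E$. Let $U=D(p)\cup D(u_1)$ be its punctured spectrum. The $L_1A$-modules are the $A$-modules $N$ with $N/(p,u_1)=0$, so Zariski descent gives
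\[
\Mod_{L_1A}\simeq\Mod_{A[1/p]}\times_{\Mod_{A[1/pu_1]}}\Mod_{A[1/u_1]}.
\]
By~\cite[Proposition 7.1]{Mathew16} and~\cite[Theorem 7.5.4.2]{HA}, the finite \'etale covers of $U$ embed fully faithfully into the finite covers of $L_1A$. It thus suffices to show that $U$ is connected and has a nontrivial $\Z/\ell$-torsor.

Write $[p](y)=y\langle p\rangle(y)$, and put $f=[p](x)$ and $h=\langle p\rangle(f)$, so that $[p^2](x)=fh$. By Weierstrass preparation, $R/f$ and $R/h$ are local and finite free over $\pi_0E$. They are therefore Cohen--Macaulay of dimension two, and their punctured spectra $Y$ and $Z$ are connected. These closed subsets cover $U$.

Since $h\equiv p\pmod f$, we have $Y\cap Z=\Spec(R/(p,f))[1/u_1]$. Modulo $p$ we can write $f=x^pf_1$, where $f_1(0)$ is a unit multiple of $u_1$ and $f_1$ has Weierstrass degree $p^2-p>0$. After inverting $u_1$, the elements $x^p$ and $f_1$ generate comaximal proper ideals. So $Y\cap Z$ is nonempty and disconnected. Hence $U$ is connected, and the Mayer--Vietoris sequence
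\[
H^0(Y;\Z/\ell)\oplus H^0(Z;\Z/\ell)\to H^0(Y\cap Z;\Z/\ell)\to H^1_{\mathrm{Zar}}(U;\Z/\ell)
\]
provides a nontrivial torsor.
\end{proof}

\end{document}
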